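\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\IH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\cc}{\mathbf c}
\newcommand{\ee}{\mathsf e}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\SL}{\mathrm{SL}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title{Irreducible Characters of Affine Lie Algebras and False Theta Functions of Higher Rank}
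\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The characters of integrable and admissible modules of an affine Lie algebra are quotients of theta functions. We extend this to all irreducible highest weight modules of non-critical level, with false theta functions in place of theta functions. At positive rational shifted level, where the numerator of the character can be an infinite series, we show that it is a false theta series and determine the exact number of sign functions that it requires. This number is the rank of the centralizer of the nilpotent element attached to the Kazhdan--Lusztig cell of the module. As a consequence, these characters are built from iterated Eichler-type integrals with modular completions, and so are those of all simple affine vertex algebras and principal $W$-algebras of non-critical level. We also show that every depth occurs.
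\end{abstract}

\maketitle

\section{Introduction and statement of results}

Kac and Peterson \cite{KP} showed that the characters of integrable highest weight modules of affine Lie algebras are Jacobi forms, and Kac and Wakimoto \cite{KW1} extended this to admissible modules. In both cases the numerator of the character is a theta function. For a general irreducible module, the character is given by a formula of Kashiwara and Tanisaki \cite{KT}. Its coefficients are values of inverse Kazhdan--Lusztig polynomials, which are defined by a recursion, and no modular structure is visible in it.

Some structure has been found in special cases. Kac and Wakimoto \cite{KW2} discovered modules of negative integral level whose numerators are theta series, either with a linear coefficient or summed over a half-space. Bezrukavnikov, Kac, and Krylov \cite{BKK} explained this through the subregular cell of the affine Weyl group. Krylov and Suzuki \cite{KS} treated the non-simply-laced case, and their appendix with Bezrukavnikov gives quasi-polynomial coefficients for the cells of ``very distinguished'' nilpotent elements. For quasi-lisse vertex algebras, Arakawa and Kawasetsu \cite{AK} obtained modular differential equations.

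A theta series over a half-space is the simplest example of a \emph{false theta function}, that is, a theta series of a positive definite lattice with sign functions inserted. Bringmann and Nazaroglu \cite{BN} constructed modular completions in the case of one sign function. Bringmann, Kaszian, Milas, and Nazaroglu \cite{BKMN1,BKMN2} treated products of sign functions through iterated Eichler-type integrals. They applied this to parafermion characters of types $A_2$ and $B_2$ at generic level, and they asked whether such modular behavior can be predicted by algebraic methods \cite[Section 8]{BKMN1}. We show that false theta functions describe all irreducible affine characters of non-critical level, and that their rank is given by a nilpotent orbit.

Let $\g$ be a simple Lie algebra and $L(\Lambda)$ an irreducible highest weight module of level $k$ over its untwisted affinization. We assume that $\kappa:=k+h^\vee\neq0$. For $\tau\in\IH$ and $z$ in the Cartan subalgebra $\mathfrak h\cong\mathfrak h^*$, put $q:=e^{2\pi i\tau}$ and $\zeta^\mu:=e^{2\pi i(\mu,z)}$. The \emph{numerator} $N_\Lambda$ is defined by
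\[
\ch_\Lambda(z;\tau):=\tr_{L(\Lambda)}q^{L_0-\frac c{24}}e^{2\pi iz}=\frac{N_\Lambda(z;\tau)}{D(z;\tau)},\qquad
D:=q^{\frac{\dim\g}{24}}\zeta^\rho(q;q)_\infty^{\rk\g}\prod_{\alpha>0}(\zeta^{-\alpha};q)_\infty(\zeta^\alpha q;q)_\infty .
\]
The denominator $D$ is a Jacobi form. If $\kappa\notin\Q_{>0}$, then $N_\Lambda$ is a finite sum of monomials \cite{KT}. We therefore assume from now on that $\kappa\in\Q_{>0}$. Then
\begin{equation}\label{eq:num}
N_\Lambda(z;\tau)=q^{\frac{(\nu_1,\nu_1)}{2\kappa}}\zeta^{\nu_1}\sum_{n\in M}f_\Lambda(n)\,q^{\frac{(n,n)}{2\kappa}}\zeta^n .
\end{equation}
Here $M$ is a lattice in the span of the finite parts of the $\Lambda$-integral roots, $\nu_1$ is orthogonal to $M$, and $f_\Lambda:M\to\Z$.

The integral Weyl group of $\Lambda$ is the semidirect product of the root lattice and the Weyl group of a semisimple group $G$. The weight $\Lambda$ singles out an element of this affine Weyl group, and hence a two-sided Kazhdan--Lusztig cell. Lusztig's bijection attaches to this cell a nilpotent element $\ee\in\operatorname{Lie}G$ (see Section \ref{sec:prelim}). We define
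\[
r(\Lambda):=\text{the dimension of a maximal torus of the centralizer of $\ee$ in $G$}.
\]
Our main result is the following.

\begin{thm}\label{thm:main}
The function $f_\Lambda$ is a finite sum of functions
\begin{equation}\label{eq:shape}
p(n)\sgn(\ell_1(n))\cdots\sgn(\ell_j(n))
\end{equation}
with $j\le r(\Lambda)$, where $p$ is a quasi-polynomial and the $\ell_i:M\to\Q$ are affine-linear. There is no such expression in which all terms have $j<r(\Lambda)$.
\end{thm}

For admissible $\Lambda$ the element $\ee$ is regular, so $r(\Lambda)=0$. For subregular $\ee$ we have $r(\Lambda)=1$ in type $A$ and $r(\Lambda)=0$ in types $D$ and $E$. This accounts for the two kinds of formulas in \cite{KW2,BKK}.

The second result gives the modular properties. The precise statements are Propositions \ref{prop:modular}, \ref{prop:integral}, and \ref{prop:reduce}.

\begin{thm}\label{thm:modular}
The numerator $N_\Lambda$ is a finite sum of terms
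\[
q^{\frac{(\xi,\xi)}{2\kappa}}\zeta^\xi\,p(\partial_z)\Theta(z;\tau),
\]
where $\xi\in\mathfrak h$, $p$ is a polynomial, and $\Theta$ is a false theta function of depth at most $r(\Lambda)$ for a lattice in the rational span of the roots. Each $\Theta$ has a completion that transforms like a vector-valued Jacobi form under $\SL_2(\Z)$. It is also a sum of ordinary theta functions multiplied by iterated Eichler-type integrals of unary theta functions, of length at most $r(\Lambda)$.
\end{thm}

In Corollary \ref{cor:voa} we deduce the corresponding statement for simple affine vertex algebras and principal $W$-algebras.

The depth of a particular numerator can be smaller than $r(\Lambda)$. For instance, a monomial is a difference of two partial theta series, but it involves no integral. Our third result shows that false theta functions of every depth are needed.

\begin{thm}\label{thm:depth}
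Let $r\ge1$ and $\g=\mathfrak{sl}_{r+2}$. There is a weight $\Lambda$ of level zero with $r(\Lambda)=r$ for which $N_\Lambda$ has no expression as in Theorem \ref{thm:modular} with all depths less than $r$.
\end{thm}

The proof of Theorem \ref{thm:main} does not compute any Kazhdan--Lusztig polynomial. We view $f_\Lambda$ as a linear functional on the affine Hecke algebra and extend it over one cell at a time. Each step corrects the functional by the positive part of a two-sided series in the Hecke parameter. This series is supported in one dimension less than the functional, and taking its positive part adds at most one dimension. So the dimension of the support never grows, and it turns out to equal the number of sign functions.

The paper is organized as follows. Section \ref{sec:prelim} states the results on cells and characters that we use. Section \ref{sec:signs} characterizes the number of sign functions through difference equations. We prove Theorem \ref{thm:main} in Section \ref{sec:KL}, Theorem \ref{thm:modular} in Section \ref{sec:modular}, and Theorem \ref{thm:depth} in Section \ref{sec:depth}. Section \ref{sec:end} lists some open questions.

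\section{Preliminaries}\label{sec:prelim}

\subsection{Affine Hecke algebras and cells}
Let $G$ be a simply connected semisimple complex group with maximal torus $T$, Weyl group $W_f$, weight lattice $X$, and root lattice $Q$. Put $W:=Q\rtimes W_f$ and $\wt W:=X\rtimes W_f$. We write $e^\lambda$ both for the translation by $\lambda\in X$ and for the character of $T$. The ring $R:=\C[X]^{W_f}$ of regular class functions on $G$ is spanned by
\[
p_\lambda:=\sum_{w\in W_f}e^{w\lambda}\qquad(\lambda\in X).
\]

Let $\cH$ be the Hecke algebra of $\wt W$ over $\cA:=\C[v^{\pm1}]$, with standard basis $T_y$ and relation $(T_s-v^{-1})(T_s+v)=0$. The bar involution is the $\C$-algebra automorphism with $\overline v=v^{-1}$ and $\overline{T_y}=T_{y^{-1}}^{-1}$. The Kazhdan--Lusztig basis is determined by
\[
\overline{C_x}=C_x,\qquad C_x\in T_x+\sum_yv\Z[v]T_y .
\]
The Bernstein elements $\theta_\lambda$ specialize to $e^\lambda$ at $v=1$. The map $e^\lambda\mapsto\theta_\lambda$ identifies $Z:=R[v^{\pm1}]$ with the center of $\cH$. The algebra $\cH$ is a finite $Z$-module, and the elements of $R$ are bar-invariant (see \cite{L0}).

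We let $\phi_x:\cH\to\cA$ be the coefficient of $C_x$, and $m_x:\C[\wt W]\to\C$ its specialization at $v=1$. In terms of inverse Kazhdan--Lusztig polynomials, $m_x(y)=(-1)^{l(y)-l(x)}Q_{x,y}(1)$.

Lusztig \cite[Theorem 4.8]{L4} constructed a bijection between two-sided cells $\cc\subset\wt W$ and nilpotent orbits of $G$. Let $\varphi:\SL_2\to G$ be a Jacobson--Morozov homomorphism for the orbit of $\cc$, chosen so that $h(v):=\varphi(\operatorname{diag}(v,v^{-1}))$ is a dominant cocharacter of $T$. Let $F_\cc$ be the centralizer of its image, and $r(\cc)$ the rank of $F_\cc$. Finally, let $J_\cc$ be the complex asymptotic algebra of $\cc$, with basis $t_x$ for $x\in\cc$, and let $A_\cc$ be its center.

We use the following known results. They are compatible with products, so it is enough to know them for simple $G$.

\begin{enumerate}
\item[(C1)] The order on cells agrees with the closure order on orbits \cite[Theorem 4(b)]{Be}. Thus the $C_x$ belonging to a closed union of orbits span a two-sided ideal. Each cell is stable under inversion.
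\item[(C2)] Identify the subquotient of $\cH$ belonging to $\cc$ with $J_\cc[v^{\pm1}]$ by $C_x\mapsto t_x$. Then $Z$ acts through an $\cA$-algebra homomorphism $\iota:Z\to A_\cc[v^{\pm1}]$. For each simple $J_\cc$-module there is a semisimple $g\in F_\cc$ such that $\iota(\chi)$ acts on it by $\chi(gh(v))$ for all $\chi\in R$. See \cite[2.4]{L2}, \cite[Proposition 1.6]{L3}, and \cite[Theorem 4.2]{L4}, or \cite[Section 2 and Theorem C]{BKaK}.
\item[(C3)] For $x\in\cc$ there are an open subgroup $K_x$ of a maximal compact subgroup of $F_\cc$ and virtual characters $\omega_{x,y}$ of $K_x$ such that
\[
m_x(\chi C_y)=\int_{K_x}\chi(g)\,\omega_{x,y}(g)\,dg\qquad(\chi\in R,\ y\in\cc).
\]
The Haar measure has mass one. The function $\omega_x:=\omega_{x,x}$ is non-negative and $\omega_x(1)>0$.
\end{enumerate}

Statement (C3) is a consequence of \cite[Theorems 1, 2, and 4]{BO}. There the $t_x$ are identified with irreducible projective representations $U_x$ of subgroups of finite index in $F_\cc$. Characters of $G$ act by restriction and tensor product. Thus $\omega_{x,y}$ is zero or, up to sign, the character of $U_y\otimes U_x^*$. The sign comes from the normalization of the basis, and it is positive for $x=y$.

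We record two consequences.

\begin{lem}\label{lem:prelim}
\begin{enumerate}
\item Number the cells $\cc_1,\cc_2,\dots$ so that their cocharacters satisfy $|h_1|\le|h_2|\le\cdots$ for the Killing form. Then the $\cA$-span $I_i$ of the $C_x$ with $x\in\cc_1\cup\dots\cup\cc_i$ is a two-sided ideal. Moreover, $(wh_i,h_j)<(h_i,h_i)$ for $j<i$ and $w\in W_f$.
\item Let $\iota_0:Z\to A_\cc[v^{\pm1}]$ be the $\cA$-algebra homomorphism with $\iota_0(\chi):=\iota(\chi)|_{v=1}$ for $\chi\in R$. Then $A_\cc[v^{\pm1}]$ is finite over $Z$ through both $\iota$ and $\iota_0$. An element of $A_\cc$ that kills all simple $J_\cc$-modules is zero.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A nilpotent element with cocharacter $h$ has nilpotency index $\langle\lambda,h\rangle+1$ on the irreducible representation of highest weight $\lambda$. Suppose that the orbit of $h'\neq h$ lies in the closure of the orbit of $h$. Then $\langle\lambda,h-h'\rangle\ge0$ for all dominant $\lambda$. Hence $(h',h-h')\ge0$ and $|h'|<|h|$, and (C1) gives the first claim. The second follows from $|h_j|\le|h_i|$ and $h_j\ne wh_i$.

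(2) The module $J_\cc[v^{\pm1}]$ is a subquotient of $\cH$, so it is finite over $\iota(Z)$. Setting $v=1$ shows that $J_\cc$ is finite over $\iota_0(R)$. This proves the first claim and shows that the Jacobson radical of $J_\cc$ is nilpotent. The algebra $J_\cc$ has the antilinear anti-involution $t_x^\dagger=t_{x^{-1}}$. For $a=\sum a_xt_x$, the coefficients of the distinguished involutions in $a^\dagger a$ add up to $\sum|a_x|^2$ \cite[Proposition 1.4]{L2}. So $a^\dagger a\ne0$ for $a\neq0$, and $J_\cc$ has no non-zero nilpotent ideal.
\end{proof}

\subsection{The character formula}
Let $\nu$ be the finite part of a $\rho$-shifted weight of level $\kappa$. The corresponding Verma module has character $q^{\frac{(\nu,\nu)}{2\kappa}}\zeta^\nu/D$. The real root $\alpha+n\delta$ acts on $\nu$ by reflection in the hyperplane $(\nu,\alpha)+n\kappa=0$.

Let $W$ be generated by the reflections in the $\Lambda$-integral roots, and let $V$ be the real span of their finite parts. As $\kappa$ is rational, each $\alpha$ that occurs does so for an arithmetic progression of $n$. So $W$ is an affine Weyl group acting on $V$. We choose $G$ with $W=Q\rtimes W_f$.

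Let $\nu=\nu_0+\nu_1$ be the $W$-dominant point in the orbit of the shifted weight of $\Lambda$, where $\nu_0\in V$ and $\nu_1\perp V$. The vector $\nu_0$ is rational, so $W\nu_0$ lies in a lattice $M$ of rational vectors in $V$. Let $W_0$ be the stabilizer of $\nu$, which is a finite standard parabolic subgroup. Write the shifted weight of $\Lambda$ as $x\nu$, with $x$ longest in $xW_0$. Then \cite[Theorem 1.1]{KT} states that \eqref{eq:num} holds with
\begin{equation}\label{eq:KT}
f_\Lambda(y\nu_0)=\sum_{u\in W_0}m_x(yu)\qquad(y\in W),
\end{equation}
and $f_\Lambda=0$ outside $W\nu_0$. The number $r(\Lambda)$ is $r(\cc)$ for the cell $\cc$ containing $x$.

\section{Products of Sign Functions and Difference Equations}\label{sec:signs}

Let $M$ be a lattice. A \emph{quasi-polynomial} on $M$ is a function that is polynomial on each coset of a sublattice of finite index. Let $\cP_r(M)$ be the span of the functions \eqref{eq:shape} with $j\le r$, where $\sgn(0):=0$ and $\cP_{-1}:=0$. The union $\cP(M)$ of these spaces is an algebra. It is stable under affine-linear substitutions, and it contains the indicator functions of rational polyhedra and of cosets of subgroups.

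The first lemma is standard (compare \cite{VG,Wo}).

\begin{lem}\label{lem:sum}
\begin{enumerate}
\item A product of signs is a linear combination of products $\prod_i\sgn(\ell_i)$ in which the $\ell_i$ have no zeros on $M$ and their linear parts form an independent subset of the original ones.
\item Let $f\in\cP(M\times\Z^k)$, and suppose that $f(a,\cdot)$ has finite support for each $a$. Then $a\mapsto\sum_nf(a,n)$ lies in $\cP(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For small rational $\epsilon$, the function $\sgn(\ell)$ is the average of $\sgn(\ell\pm\epsilon)$. So we may assume that there are no zeros. If the linear parts are dependent, then some non-empty sum $\sum_{i\in I}a_i\ell_i$ with all $a_i\neq0$ is a constant $\le0$. Thus $\prod_{i\in I}(1+\sgn(a_i\ell_i))=0$, which expresses the product through shorter ones.

(2) We may assume that $k=1$. First, $g(a,n):=\sum_{|j|\le n}f(a,j)$ lies in $\cP(M\times\Z)$. To see this, we may take for $f$ a polynomial times the indicator functions of a coset and a polyhedron. Then $j$ runs through an arithmetic progression. On residue classes of $(a,n)$, its endpoints are a maximum and a minimum of affine-linear functions, and the sum is polynomial in $a$ and these endpoints.

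Now replace each sign in $g$ that depends on $n$ by its limit as $n\to\infty$. The result is quasi-polynomial in $n$ and equals $\sum_jf(a,j)$ for large $n$. So it does not depend on $n$, and we may put $n=0$.
\end{proof}

The ring $\C[M]$ acts on functions by $(e^af)(n):=f(n+a)$. We call the zero set of the annihilator of $f$ in the torus $\operatorname{Spec}\C[M]$ the \emph{spectrum} of $f$, and write $\dim f$ for its dimension. The next lemma lets us count sign functions without finding them. Its last step uses the flipping of cones familiar from \cite{La}.

\begin{lem}\label{lem:dim}
A function $f\in\cP(M)$ lies in $\cP_r(M)$ if and only if $\dim f\le r$.
\end{lem}

\begin{proof}
Consider a term \eqref{eq:shape} with independent linear parts, and let $U\subset M$ be their common kernel. For suitable $N$, the term is killed by $(e^{Nu}-1)^N$ for all $u\in U$. So its dimension is at most $j$.

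For the converse it suffices to show that $f\in\cP_r$ and $\dim f<r$ imply $f\in\cP_{r-1}$, where $r\ge1$. By restricting to cosets, we may assume that all quasi-polynomials are polynomials. We discard the terms in $\cP_{r-1}$ and group the others as $f=\sum_Uf_U$, according to the kernel $U$ of corank $r$. The spectrum of $f_U$ lies in the $r$-dimensional subtorus $U^\perp$. It also lies in the union of the spectrum of $f$ and the other subtori. Hence $\dim f_U<r$.

Choose a complement $M=U\oplus M'$. Then a non-zero element of $\C[M']$ kills $f_U$. Expand $f_U$ in monomials in the coordinates of $U$. Each coefficient $g\in\cP(M')$ is a torsion element for $\C[M']$, and we must show that $g\in\cP_{r-1}(M')$.

Choose a real linear form $\xi$ that is injective on $M'$. In each term of $g$ with $r$ independent signs, replace some $\ell_i$ by $-\ell_i$ so that $\xi$ is a positive combination of the linear parts. Modulo shorter products, the product of the signs is then $2^r$ times the indicator function of $\{\ell_1>0,\dots,\ell_r>0\}$. Thus $g=g_++g'$, where $g'\in\cP_{r-1}$ and $\xi$ is proper and bounded below on the support of $g_+$. Since $g$ and $g'$ are torsion, so is $g_+$. If $g_+\ne0$, then $\xi$ has a unique minimum on its support. Comparing extreme terms then shows that no non-zero element of $\C[M']$ kills $g_+$. Hence $g_+=0$.
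\end{proof}

\section{Numerators of Irreducible Characters}\label{sec:KL}

The main step towards Theorem \ref{thm:main} is the following statement on inverse Kazhdan--Lusztig polynomials.

\begin{prop}\label{prop:KL}
For $x\in\cc$ and $y\in\wt W$, the function $\lambda\mapsto m_x(e^\lambda y)$ lies in $\cP_{r(\cc)}(X)$.
\end{prop}

Its proof needs a projection onto the ideals $I_i$ and a class of functionals adapted to $\cP$.

\subsection{Projection onto a cell ideal}
Let $\wh\cH$ consist of the sums $\sum a_yC_y$ with $a_y\in\C((v))$ and $a_y\to0$ in the $v$-adic topology. The \emph{order} of such a sum is the least order of its coefficients. The basis $T_y$ gives the same completion and the same order. Hence multiplication by a fixed element of $\cH$ lowers orders by a bounded amount.

Fix $i\ge2$, and write $I:=I_{i-1}$, $I':=I_i$, and $h:=h_i$. Let $\wh I$ be the closure of $I$ in $\wh\cH$. We identify weights and coweights by the Killing form, and choose an integer $N>0$ with $\frac N2h\in X$. Define
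\[
\Xi:=\left\{v^{N(h,h)}e^{-\mu}:\mu\in W_f\cdot Nh\right\},\qquad\Omega:=\prod_{\xi\in\Xi}(1-\xi)\in Z .
\]
Let $b_n\in Z$ be the complete symmetric function of degree $n$ in $\Xi$. The next lemma is an explicit form of the splitting of the completed Hecke algebra into cells, which goes back to \cite{L2}.

\begin{lem}\label{lem:proj}
We have $\Omega I'\subset I$, and $\Omega$ is invertible on $\wh I$ with inverse $\sum_{n\ge0}b_n$. The $Z$-linear map
\[
\pi:I'\to\wh I,\qquad\pi(a):=\sum_{n\ge0}b_n\Omega a,
\]
is the identity on $I$. For $y\in\cc_i$, the element $\pi(C_y)$ has positive order.
\end{lem}

\begin{proof}
The weight $\frac N2h$ extends to a character of the connected Levi subgroup $Z_G(h)$, which contains $F_{\cc_i}$. Conjugation by $\varphi\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ inverts this character and fixes $F_{\cc_i}$ pointwise. Hence its square $e^{Nh}$ is trivial on $F_{\cc_i}$. A semisimple $g\in F_{\cc_i}$ can be conjugated into $T$ inside $Z_G(h)$, and then $v^{N(h,h)}e^{-Nh}$ takes the value one at $gh(v)$. By (C2) and Lemma \ref{lem:prelim}(2), $\Omega$ kills $I'/I$.

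For $j<i$ and $g\in T$, Lemma \ref{lem:prelim}(1) shows that the value of each $\xi\in\Xi$ at $gh_j(v)$ is a constant times a positive power of $v$. By (C2) and Lemma \ref{lem:prelim}(2) again, the elementary symmetric functions of $\Xi$ of positive degree act on $I_j/I_{j-1}$ by matrices with entries in $v\C[v]$. On $I$ they act by block triangular matrices with entries of order bounded below. In a product of $k$ such matrices, each term contains fewer than $i$ off-diagonal blocks. So the product raises orders by at least $k-O(1)$.

The element $b_n$ is a linear combination of such products with $k\ge n/|\Xi|$. Hence $\sum b_n$ converges on $\wh I$, and it is inverse to $\Omega$.

For the last claim, use the $\cA$-bilinear form with $\langle T_x,T_y\rangle=\delta_{x,y}$, extended by continuity. It satisfies $\langle a,b\rangle=\langle1,a^*b\rangle$, where $T_x^*:=T_{x^{-1}}$. Also $\langle C_x,C_y\rangle\in\delta_{x,y}+v\Z[v]$.

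The element $b:=C_y-\pi(C_y)$ is killed by $\Omega$. For $a\in I$ we have $a^*\in I$. So $a^*b$ lies in $\wh I$ and is killed by $\Omega$, which forces $a^*b=0$. Therefore
\[
\langle C_x,\pi(C_y)\rangle=\langle C_x,C_y\rangle\in v\Z[v]\qquad\text{for all }C_x\in I .
\]
Take for $C_x$ a basis element whose coefficient in $\pi(C_y)$ has least order. The left-hand side has that same order, which is thus positive.
\end{proof}

\subsection{Tame functionals}
A \emph{functional} on a $Z$-module $E$ is an $\cA$-linear map $\phi$ from $E$ to the space $\C[[v,v^{-1}]]$ of two-sided formal series. Its annihilator is $\mathfrak a:=\{z\in Z:\phi(zE)=0\}$, and we put $\dim\phi:=\dim Z/\mathfrak a$. We call $\phi$ \emph{tame} if, for every $a\in E$, the function
\[
(\lambda,j)\mapsto[v^j]\,\phi(p_\lambda a)
\]
lies in $\cP(X\times\Z)$. Here $[v^j]$ denotes the coefficient of $v^j$.

We use two kinds of families indexed by $n\in\Z^k$. A family $z_n\in Z$ is \emph{piecewise} if $(n,\mu,j)\mapsto[v^je^\mu]z_n$ lies in $\cP$. A family $a_n\in E$ is \emph{recurrent} if, in each coordinate of $n$, it satisfies a linear recurrence whose characteristic polynomial lies in $Z[t]$ and is a product of factors $t-v^je^\mu$.

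\begin{lem}\label{lem:tame}
\begin{enumerate}
\item The family $p_\lambda$ is piecewise. So are the complete symmetric functions of a finite $W_f$-stable multiset of monomials $v^je^\mu$, and products of piecewise families.
\item Let $\phi$ be tame. If $a_n$ is recurrent, or if $a_n=z_na$ with $z_n$ piecewise, then $(n,j)\mapsto[v^j]\phi(a_n)$ lies in $\cP$.
\item The two actions $\iota$ and $\iota_0$ of $Z$ on $J_\cc[v^{\pm1}]$ have the same tame functionals, and they give the same dimension to each functional.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first two coefficient functions count solutions of linear equations and inequalities. The third is a finite convolution. So Lemma \ref{lem:sum}(2) applies.

(2) We have $z_n=|W_f|^{-1}\sum_{\mu,j}([v^je^\mu]z_n)v^jp_\mu$, so the second case follows from Lemma \ref{lem:sum}(2).

Now consider a recurrence in one variable with characteristic roots $\xi$. Its solutions are combinations of their initial values, with coefficients $z_n\in Z$. The series $\sum_{n\ge0}z_nt^n$ is an element of $Z[t]$ divided by $\prod(1-\xi t)$. The same holds for $n<0$, with $\xi^{-1}$ in place of $\xi$. So $z_n$ is piecewise by (1). Applying this in each coordinate reduces the first case to the second.

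(3) By Lemma \ref{lem:prelim}(2), both dimensions equal the dimension computed over $A_\cc[v^{\pm1}]$.

On a simple module with parameter $g$, conjugated into $T$ inside $Z_G(h)$, the elements $\iota_0(p_\lambda)$ and $\iota(p_\lambda)$ act by
\[
\sum_we^{w\lambda}(g)\qquad\text{and}\qquad\sum_we^{w\lambda}(g)\,v^{\langle w\lambda,h\rangle}.
\]
For $\varpi$ in a basis of $X$, put $B:=\max_w|\langle w\varpi,h\rangle|$ and
\[
P(t):=\prod_{w\in W_f}\prod_{|j|\le B}(t-v^je^{w\varpi})\in Z[t].
\]
In the direction $\varpi$, the first sum satisfies the recurrence $\iota(P)$ and the second satisfies $\iota_0(P)$. By Lemma \ref{lem:prelim}(2), these recurrences hold in $A_\cc[v^{\pm1}]$. So $\iota_0(p_\lambda)a$ is recurrent for $\iota$, and $\iota(p_\lambda)a$ is recurrent for $\iota_0$. Now apply (2).
\end{proof}

\subsection{Expression in terms of sign functions}
We can now carry out the induction over cells.

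\begin{proof}[Proof of Proposition \ref{prop:KL}]
Put $r:=r(\cc)$. We show by induction on $i$ that $\phi_x|_{I_i}$ is tame and has dimension at most $r+1$. It is zero until we reach $\cc_i=\cc$.

\emph{The cell of $x$.} For $\cc_i=\cc$, the functional factors through $J_\cc[v^{\pm1}]$, where we may use the action $\iota_0$. By (C3), it is killed by all $\chi\in R$ that vanish on $F_\cc$. The complexified representation ring of $F_\cc$ has dimension $r$ \cite{Se}. So the dimension of the functional is at most $r+1$.

By (C3), the numbers $m_x(p_\lambda C_y)$ for fixed $y\in\cc$ are the Fourier coefficients of a complex measure on the compact torus. They are integers. By the idempotent theorem \cite{Co}, such a function of $\lambda$ is a finite linear combination of indicator functions of cosets of subgroups. This proves tameness.

\emph{Two extensions.} Now let $\cc_i$ come after $\cc$, and use the notation of Lemma \ref{lem:proj}. Let $\mathfrak a$ be the annihilator of $\phi_x|_I$, so that $\dim Z/\mathfrak a\le r+1$. This ideal is bar-stable. The functional $\phi_x$ extends continuously to $\wh I$, where it is still killed by $\mathfrak a$. For $a\in I'$ define
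\[
\phi^+(a):=\phi_x(\pi(a))\in\C((v)),\qquad\phi^-(a):=\overline{\phi^+(\overline a)}\in\C((v^{-1})).
\]
Both functionals extend $\phi_x|_I$ and are killed by $\mathfrak a$. We have
\[
[v^j]\phi^+(p_\lambda a)=\sum_{n\ge0}[v^j]\phi_x(b_np_\lambda\Omega a),
\]
and this sum is finite for each $(\lambda,j)$. By Lemmas \ref{lem:tame} and \ref{lem:sum}(2), $\phi^+$ is tame. Since $\overline{p_\lambda}=p_\lambda$, so is $\phi^-$.

\emph{Their difference.} The tame functional $\Psi:=\phi^+-\phi^-$ factors through $I'/I$, so it is killed by $\mathfrak a$ and by $\Omega$. If $z\Omega\in\mathfrak a$, then $\phi_x(z\wh I)=\phi_x(z\Omega\wh I)=0$, and hence $z\in\mathfrak a$. Thus $\Omega$ is not a zero divisor modulo $\mathfrak a$, and
\begin{equation}\label{eq:drop}
\dim\Psi\le r .
\end{equation}

\emph{The correction.} Let $\psi$ be the functional on $I'/I=J_{\cc_i}[v^{\pm1}]$ with $\psi(t_y):=\phi^+(C_y)$ for $y\in\cc_i$. Since $\phi_x$ vanishes on these $C_y$, we have
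\begin{equation}\label{eq:corr}
\phi_x|_{I'}=\phi^+-\psi .
\end{equation}
By Lemma \ref{lem:proj}, $\phi^+(C_y)$ contains only positive powers of $v$. As $C_y$ is bar-invariant, $\phi^-(C_y)$ contains only negative powers. Therefore
\begin{equation}\label{eq:trunc}
\psi(a)=\sum_{j>0}v^j\,[v^j]\Psi(a)\qquad\text{for all }a\in J_{\cc_i}.
\end{equation}

The action of $\iota_0(R)$ preserves $J_{\cc_i}$. So \eqref{eq:trunc} and Lemma \ref{lem:tame}(3) show that $\psi$ is tame. Let $\mathfrak p$ be the ideal of those $\chi\in R$ for which $\iota_0(\chi)$ kills $\Psi$. By \eqref{eq:drop} and Lemma \ref{lem:tame}(3), $R/\mathfrak p$ embeds in a finitely generated algebra of dimension at most $r$. So $\dim R/\mathfrak p\le r$. By \eqref{eq:trunc}, $\iota_0(\mathfrak p)$ also kills $\psi$, which gives $\dim\psi\le r+1$. Now \eqref{eq:corr} completes the induction.

\emph{Specialization.} The family $\theta_\lambda T_y$ is recurrent, with polynomial $\prod_w(t-e^{w\varpi})$ in the direction $\varpi$. Summing $[v^j]\phi_x(\theta_\lambda T_y)$ over $j$ shows that $\lambda\mapsto m_x(e^\lambda y)$ lies in $\cP(X)$.

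Let $\mathfrak a$ now be the annihilator of $\phi_x$ on $\cH$. As $\phi_x$ takes values in $\cA$, the element $v-1$ is not a zero divisor modulo $\mathfrak a$. So $\dim Z/(\mathfrak a,v-1)\le r$. The image of $\mathfrak a$ in $R$ kills our function, and $\C[X]$ is finite over $R$. Hence the function has dimension at most $r$, and Lemma \ref{lem:dim} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $r:=r(\Lambda)$ and $u_0:=\sum_{u\in W_0}u$. By \eqref{eq:KT}, for $y\in W_f$ the function
\begin{equation}\label{eq:cosetfn}
\lambda\mapsto m_x(e^\lambda yu_0)
\end{equation}
equals $f_\Lambda(y\nu_0+\lambda)$ on $Q$ and vanishes on $X\setminus Q$. The cosets $y\nu_0+Q$ cover $W\nu_0$. So Proposition \ref{prop:KL} gives $f_\Lambda\in\cP_r(M)$.

Suppose that $f_\Lambda\in\cP_{r-1}(M)$. Since $f_\Lambda\neq0$, we have $r\ge1$. By Lemma \ref{lem:dim}, the functions \eqref{eq:cosetfn} are killed by an ideal $\mathfrak p\subset R$ with $\dim R/\mathfrak p<r$. Thus $m_x$ vanishes on $\mathfrak p\,\C[\wt W]u_0$. As $x$ is longest in $xW_0$, we have $C_xu_0=|W_0|C_x$ at $v=1$.

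For $\chi\in\mathfrak p$, let $\chi^\dagger\in R$ be its complex conjugate on the compact torus. Then (C3) gives
\[
0=m_x(\chi\chi^\dagger C_x)=\int_{K_x}|\chi(g)|^2\omega_x(g)\,dg .
\]
So $\chi$ vanishes near the identity of $K_x$, and hence on a maximal torus of $F_\cc$. The image of this torus in $\operatorname{Spec}R$ has dimension $r$. This contradicts $\dim R/\mathfrak p<r$.
\end{proof}

\section{Modular Properties of the Characters}\label{sec:modular}

\subsection{False theta functions and their completions}
The construction in this subsection follows \cite{BN,BKMN1,BKMN2} and uses the generalized error functions of \cite{ABMP,Na}. We include proofs, because we need arbitrary rank and a completion that is holomorphic in the elliptic variable.

Let $L$ be an even lattice spanning a Euclidean space $V$ of dimension $N$. We extend the scalar product bilinearly to $V_\C$ and write $x^2:=(x,x)$. For linearly independent vectors $\bm v=(v_1,\dots,v_r)$ in $L\otimes\Q$, put
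\[
\sigma_{\bm v}(y):=\prod_{i=1}^r\sgn((v_i,y)),\qquad
E_{\bm v}(x):=\int_V\sigma_{\bm v}(y)e^{-\pi(y-x)^2}dy\quad(x\in V_\C).
\]
For $n\in V$, let $\bm v(n)$ consist of those $v_i$ that are orthogonal to $n$. Dominated convergence gives
\[
\sigma^*_{\bm v}(n):=\lim_{s\to+\infty}E_{\bm v}(sn)=E_{\bm v(n)}(0)\prod_{(v_i,n)\neq0}\sgn((v_i,n)).
\]
For $\mu\in L^*/L$, we call
\[
\Theta_{\bm v,\mu}(z;\tau):=\sum_{n\in\mu+L}\sigma^*_{\bm v}(n)\,q^{\frac{n^2}2}e^{2\pi i(n,z)}
\]
a \emph{false theta function of depth $r$}. For $r=0$ it is the ordinary theta function $\vartheta_\mu$.

The completion depends on a second pair of variables $(u,w)$ and on a square root of $-i(w-\tau)$. Let $\mathcal D$ be the connected set of $(\tau,s)\in\IH\times\C^\times$ with $w:=\tau+is^2\in\IH$. For $z,u\in V_\C$ define
\[
\wh\Theta_{\bm v,\mu}(z,u;\tau,s):=\sum_{n\in\mu+L}E_{\bm v}(sn+x_0)\,q^{\frac{n^2}2}e^{2\pi i(n,z)},\qquad x_0:=\frac{i(z-u)}s .
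\]
Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$, and let $j_\tau$ be a holomorphic square root of $c\tau+d$. Recall the classical transformation
\begin{equation}\label{eq:theta}
\vartheta_\mu\left(\frac z{c\tau+d};\gamma\tau\right)=j_\tau^Ne^{\frac{\pi icz^2}{c\tau+d}}\sum_{\mu'}\varrho_{\mu,\mu'}\vartheta_{\mu'}(z;\tau),
\end{equation}
where $\varrho=\varrho(\gamma,j)$ is the matrix of the Weil representation.

\begin{prop}\label{prop:modular}
The function $\wh\Theta_{\bm v,\mu}$ is holomorphic on $V_\C^2\times\mathcal D$. As $s\to+\infty$, it tends to $\Theta_{\bm v,\mu}(z;\tau)$, locally uniformly in $z$ and $u$. It satisfies
\[
\wh\Theta_{\bm v,\mu}\left(\frac z{c\tau+d},\frac u{cw+d};\gamma\tau,\frac s{j_\tau j_w}\right)=j_\tau^Ne^{\frac{\pi icz^2}{c\tau+d}}\sum_{\mu'}\varrho_{\mu,\mu'}\wh\Theta_{\bm v,\mu'}(z,u;\tau,s).
\]
For $l,l'\in L$, the shift $(z,u)\mapsto(z+l\tau+l',u+lw+l')$ multiplies it by $q^{-\frac{l^2}2}e^{-2\pi i(l,z)}$.
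\end{prop}

\begin{proof}
For $\beta>0$, and hence by continuation for $|\arg\beta|<\frac\pi4$, we have
\[
E_{\bm v}(x)=\beta^N\int_V\sigma_{\bm v}(y)e^{-\pi(\beta y-x)^2}dy .
\]
Inserting this and collecting the terms in $n$ gives
\begin{equation}\label{eq:average}
\wh\Theta_{\bm v,\mu}(z,u;\tau,s)=\beta^N\int_V\sigma_{\bm v}(y)\,e^{-\pi(\beta y-x_0)^2}\,\vartheta_\mu(u-is\beta y;w)\,dy .
\end{equation}
The sum and integral converge absolutely and locally uniformly provided that
\[
\operatorname{Im}(w)\operatorname{Re}(\beta^2)-(\operatorname{Re}(s\beta))^2>0 .
\]
The left-hand side is a real quadratic form in $\beta$ of determinant $-\operatorname{Im}(w)\operatorname{Im}(\tau)<0$. It is therefore positive at some $\beta$, and one of $\pm\beta$ has $|\arg|<\frac\pi4$. This proves holomorphy.

The limit follows by dominated convergence, using $|E_{\bm v}(x)|\le e^{\pi(\operatorname{Im}x)^2}$. The elliptic shift sends $x_0$ to $x_0+sl$, so its effect follows by shifting $n$.

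It suffices to prove the modular transformation for small $s$. On its left-hand side, $w$ is replaced by $\gamma w$ and $x_0$ by $x_1:=\frac is(\frac{j_w}{j_\tau}z-\frac{j_\tau}{j_w}u)$. Apply \eqref{eq:average} there with $\beta=j_\tau/j_w$, which is close to one. The theta function becomes $\vartheta_\mu(\frac{u-isy}{cw+d};\gamma w)$, and we apply \eqref{eq:theta} to it. From $j_w^2=j_\tau^2+ics^2$ we obtain
\[
-(\beta y-x_1)^2+\frac{ic(u-isy)^2}{cw+d}=-(y-x_0)^2+\frac{icz^2}{c\tau+d}.
\]
The claim now follows from \eqref{eq:average} with $\beta=1$.
\end{proof}

By a \emph{unary theta function} we mean a series $\sum_n(n,\hat v)e^{\pi in^2w+2\pi i(n,z)}$, where $\hat v$ is a unit vector and $n$ runs through a rational coset of a lattice in $\mathbb R\hat v$.

\begin{prop}\label{prop:integral}
A false theta function of depth $r$ is a finite linear combination of functions
\[
\vartheta(z;\tau)\int_\tau^{\tau+i\infty}\frac{g_1(z;w_1)}{\sqrt{i(w_1-\tau)}}\int_\tau^{w_1}\cdots\int_\tau^{w_{j-1}}\frac{g_j(z;w_j)}{\sqrt{i(w_j-\tau)}}\,dw_j\cdots dw_1
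\]
with $0\le j\le r$. Here the $g_i$ are unary theta functions and $\vartheta$ is an ordinary theta function of rank $N-j$. The paths are vertical and the square roots are principal.
\end{prop}

\begin{proof}
Let $\hat v_i:=v_i/|v_i|$. Let $x^{(i)}$ be the projection of $x$ to $v_i^\perp$, and let $\bm v^{(i)}$ consist of the projections of the other $v_j$. Integration by parts gives
\[
\frac\partial{\partial s}E_{\bm v}(sn)=2\sum_{i=1}^r(n,\hat v_i)e^{-\pi s^2(n,\hat v_i)^2}E_{\bm v^{(i)}}(sn^{(i)}).
\]
Take $u=z$. In the $i$-th term, split $\mu+L$ into cosets of $(L\cap\mathbb Rv_i)\oplus(L\cap v_i^\perp)$. Then $\partial_s\wh\Theta_{\bm v,\mu}(z,z;\tau,s)$ becomes a finite sum of products
\[
2g(z;w)\,\wh\Theta_{\bm v^{(i)},\mu'}(z^{(i)},z^{(i)};\tau,s),
\]
with $g$ a unary theta function. At $s=0$ the completion equals $E_{\bm v}(0)\vartheta_\mu(z;\tau)$, and for $s>0$ we have $2\,ds=dw/\sqrt{i(w-\tau)}$. We integrate, use induction on $r$, and finally let $s\to+\infty$.
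\end{proof}

\subsection{Decomposition of the numerator}
It remains to remove the constant terms from the functions $\ell_i$.

\begin{prop}\label{prop:reduce}
Let $M$ be a lattice with a rational positive definite form, and let $f\in\cP_r(M)$. Then $\sum_{n\in M}f(n)q^{\frac{n^2}2}e^{2\pi i(n,z)}$ is a finite sum of terms
\[
q^{\frac{\xi^2}2}e^{2\pi i(\xi,z)}\,p(\partial_z)\Theta_{\bm v,\mu}(z;\tau).
\]
Here $\Theta_{\bm v,\mu}$ has depth at most $r$ and belongs to an even lattice $L\subset M\otimes\Q$, and $\xi\in M\otimes\Q$ is orthogonal to $L$.
\end{prop}

\begin{proof}
We use induction on the rank of $M$. By Lemma \ref{lem:sum}(1), we may assume that $f$ is a single term \eqref{eq:shape} with $\ell_i(n)=(v_i,n)+c_i$ and independent $v_i$. Choose an even sublattice $L$ of finite index such that $M\subset L^*$ and $p$ is polynomial on its cosets. Then the series with coefficients $p\,\sigma^*_{\bm v}$ has the required form, with $\xi=0$.

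The difference $f-p\,\sigma^*_{\bm v}$ vanishes unless $|(v_i,n)|\le|c_i|$ for some $i$. So it is supported on finitely many hyperplanes $\xi+v_i^\perp$ with $\xi\in\Q v_i$. Using their indicator functions, we split it into pieces supported on one hyperplane each. Every sign in these pieces has one of the linear parts $(v_i,\cdot)$. By Lemma \ref{lem:sum}(1), each piece lies in $\cP_{r-1}$ on its hyperplane. We factor out $q^{\frac{\xi^2}2}e^{2\pi i(\xi,z)}$ and apply the induction hypothesis to a lattice in $v_i^\perp$ containing the translated support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modular}]
In \eqref{eq:num}, replace $n$ by $\kappa n$ and use the form $\kappa(\cdot,\cdot)$ on $\kappa^{-1}M$. The claim follows from Theorem \ref{thm:main} and Propositions \ref{prop:reduce}, \ref{prop:modular}, and \ref{prop:integral}.
\end{proof}

We now set $z=0$. Let $\eta$ be Dedekind's function and $E_2$ the Eisenstein series of weight two with constant term one. For a homogeneous polynomial $p$, put
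\[
\wh F_{p,\bm v,\mu}(\tau,s):=\left[p(\partial_z)\left(e^{\frac{\pi^2}6E_2(\tau)z^2}\,\wh\Theta_{\bm v,\mu}(z,0;\tau,s)\right)\right]_{z=0},\qquad
F_{p,\bm v,\mu}(\tau):=\lim_{s\to+\infty}\wh F_{p,\bm v,\mu}(\tau,s).
\]
The anomaly of $E_2$ cancels the exponential factor in Proposition \ref{prop:modular}. So $(\wh F_{p,\bm v,\mu})_\mu$ transforms like a vector-valued modular form of weight $\frac N2+\deg p$.

\begin{cor}\label{cor:voa}
The following characters are finite linear combinations of functions $q^aE_2^j\eta^{-m}F_{p,\bm v,\mu}$, with $a\in\C$ and $j\in\mathbb N_0$:
\begin{enumerate}
\item the character of every simple affine vertex algebra $L_k(\g)$ with $k\neq-h^\vee$, where $m=\dim\g$;
\item the character of every irreducible highest weight module of the principal $W$-algebra of $\g$ at non-critical level, where $m=\rk\g$.
\end{enumerate}
\end{cor}

\begin{proof}
The lowest Taylor term of $D$ at $z=0$ is $\eta^{\dim\g}\prod_{\alpha>0}2\pi i(\alpha,z)$. So the character in (1) is $\eta^{-\dim\g}$ times a linear combination of Taylor coefficients of $N_\Lambda$. By \cite[Theorem 7.7.1]{Ar}, the character in (2) is $\eta^{-\rk\g}N_\Lambda(0;\tau)$ for a suitable $\Lambda$.

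If $\kappa\notin\Q_{>0}$, then $N_\Lambda$ is a finite sum and the zero lattice suffices. Otherwise we use Theorem \ref{thm:modular}. Each Taylor coefficient of $\Theta_{\bm v,\mu}$ is a linear combination of functions $E_2^jF_{p,\bm v,\mu}$, which gives the claim.
\end{proof}

\section{Characters of Arbitrary Depth in Type $A$}\label{sec:depth}

Let $\cQ_j(M)$ be the span of the products $\mathbf 1_Af$, where $A$ is a rational affine subspace and $f\in\cP_j(M)$. If $N_\Lambda$ is expressed as in Theorem \ref{thm:modular} with depths at most $j$, then comparing coefficients of $\zeta^n$ gives $f_\Lambda\in\cQ_j(M)$. So we need a test for membership in $\cQ_j$.

For $f\in\cP(M)$ and $u\in M$, the function $k\mapsto f(n+ku)$ agrees with a quasi-polynomial for large $k$. Let $f^u(n)$ be the value of this quasi-polynomial at $k=0$, and put $\nabla_uf:=f^u-f^{-u}$. Both operations commute with $\C[M]$.

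\begin{lem}\label{lem:jump}
The space $\cQ_j$ is a $\C[M]$-module and is stable under $f\mapsto f^u$. Moreover, $\nabla_u\cQ_j\subset\cQ_{j-1}$.
\end{lem}

\begin{proof}
Stability under translations is clear. The function $f^u$ is obtained by replacing each sign that varies along $u$ by its limit. We have $(\mathbf 1_Af)^u=\mathbf 1_Af^u$ if $u$ is parallel to $A$, and $(\mathbf 1_Af)^u=0$ otherwise. A term in which no sign varies along $u$ cancels in $\nabla_u$. Every other term loses a sign.
\end{proof}

Let $G=\SL_{r+2}$. The cell $\cc_2$ belongs to the minimal nilpotent orbit. Put $\alpha:=\epsilon_1-\epsilon_2$ and $\beta_i:=\epsilon_1-\epsilon_{i+2}$ for $1\le i\le r$. These roots form a basis of $Q$. Up to conjugacy, $F_{\cc_2}$ is a connected group with maximal torus $S:=\ker e^\alpha$ of dimension $r$. Its Weyl density is
\[
\Delta:=\prod_{i\ne j}\left(1-e^{\beta_i-\beta_j}\right).
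\]

\begin{lem}\label{lem:P}
There are $x\in\cc_2$ and $P\in R$ such that $P|_S\ne0$ and
\begin{equation}\label{eq:conv}
m_x(e^\lambda P)=\frac1{|W_f|}\int_{K_x}p_\lambda(g)\,\omega_x(g)\,dg\qquad(\lambda\in X).
\end{equation}
Moreover, there are $a,b\in\C[X]$ with $a(1)\neq0$ and
\begin{equation}\label{eq:div}
aP\equiv b\,\Delta\prod_{i=1}^r\left(1-e^{-\beta_i}\right)\pmod{1-e^\alpha}.
\end{equation}
\end{lem}

\begin{proof}
We work at $v=1$. Let $\varepsilon\in\C[W_f]$ be the idempotent of the sign character. Since $\varepsilon e^\lambda\varepsilon=|W_f|^{-1}p_\lambda\varepsilon$, we can write $\varepsilon C_y\varepsilon=P_y\varepsilon$ with $P_y\in R$. Let $W^\circ$ be the set of elements that are shortest in their $W_f$-double coset. Then $P_y=0$ for $y\notin W^\circ$. By \cite{LX}, every cell meets $W^\circ$.

For $x\in W^\circ$ and a simple reflection $s\in W_f$, the functional $m_x$ vanishes on left and right multiples of $C_s=1+s$. So $m_x(y)=m_x(\varepsilon y\varepsilon)$ for all $y$. Together with (C3), this gives \eqref{eq:conv} for every $x\in W^\circ$, with $P=P_x$.

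If $y$ lies in an earlier cell than $x\in W^\circ$, then
\[
\int_{K_x}|P_y|^2\omega_x\,dg=m_x(P_y^\dagger P_yP_x)=m_x(P_y^\dagger P_xC_y)=0 .
\]
Thus $P_y$ vanishes on the maximal tori of $F_\cc$ for all cells $\cc$ that come after the cell of $y$.

A semisimple element of $F_{\cc_i}$ with $i\ge3$ commutes with a nilpotent matrix of rank at least two. It therefore has at most $r$ distinct eigenvalues, whereas a general element of $S$ has $r+1$. Choose $\chi\in R$ that vanishes on all these $F_{\cc_i}$ but not on $S$. By (C3), a power of $\chi$ lies in $I_2$. It is thus a linear combination of the $P_y$ with $y\in\cc_1\cup\cc_2$. Those with $y\in\cc_1$ vanish on $S$. So there is $x\in\cc_2\cap W^\circ$ for which $P:=P_x$ does not vanish on $S$.

The identity components of the kernels of $e^{\beta_i}$ and $e^{\beta_i-\beta_j}$ in $S$ are maximal tori of centralizers of nilpotents of Jordan types $(3,1,\dots,1)$ and $(2,2,1,\dots,1)$. So $P$ vanishes on them. On those of the second kind it vanishes to order at least two, because it is invariant under the reflection in $\beta_i-\beta_j$. Hence $\Delta\prod_i(1-e^{-\beta_i})$ divides $P$ in the local ring of $S$ at the identity. This is \eqref{eq:div}.
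\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
Take $x$ as in Lemma \ref{lem:P} and put $f(\lambda):=m_x(e^\lambda)$. Write $x=x_1x_2$ with $x_1\in W$ and $x_2$ of length zero. Let $\Lambda$ be the weight of level zero with shifted weight $x_1\rho$, so that $r(\Lambda)=r$. We have $f(\lambda)=m_{x_1}(e^\lambda x_2^{-1})$. By \eqref{eq:KT}, $f$ is a translate of the restriction of $f_\Lambda$ to one coset, extended by zero. So it suffices to show that $f\notin\cQ_{r-1}(X)$.

Choose $\omega\in\C[X]$ with $\omega|_S=\omega_x|_S$. By \eqref{eq:conv} and the Weyl integration formula, $(Pf)(\lambda)$ is a positive multiple of
\[
\sum_{w\in W_f}(\omega\Delta\mathbf 1_{\Z\alpha})(w\lambda).
\]
The operation $(\cdot)^\alpha$ kills the terms with $w\alpha\ne\pm\alpha$. The remaining terms are all equal. Hence $Pf^\alpha=c\,\omega\Delta\mathbf 1_{\Z\alpha}$ with $c>0$.

Let $H$ be the indicator function of $\Z\alpha+\sum_i\mathbb N_0\beta_i$. It is killed by $1-e^\alpha$, and $\prod_i(1-e^{-\beta_i})H=\mathbf 1_{\Z\alpha}$. By \eqref{eq:div}, the function
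\[
g:=bf^\alpha-c\,a\omega H
\]
is killed by $P$. It is also killed by $(1-e^{N\alpha})^N$ for some $N$. Put $a_1:=(1+e^\alpha+\dots+e^{(N-1)\alpha})^N$. Then $a_1g$ is killed by the coprime elements $P$ and $(1-e^\alpha)^N$. Since $X$ has rank $r+1$, Lemma \ref{lem:dim} gives $a_1g\in\cP_{r-1}$.

Suppose that $f\in\cQ_{r-1}$. Then $a_1a\omega H\in\cQ_{r-1}$, and Lemma \ref{lem:jump} yields
\[
0=\nabla_{\beta_1}\cdots\nabla_{\beta_r}(a_1a\omega H)=a_1a\omega\,\mathbf 1_Q .
\]
The sum of the right-hand side over $X/Q$ is $a_1(1)a(1)\omega(1)\neq0$. This is a contradiction.
\end{proof}

\section{Conclusion and future work}\label{sec:end}

We have shown that false theta functions describe all irreducible highest weight characters of untwisted affine Lie algebras at non-critical level. The number of sign functions is determined exactly by a nilpotent orbit. For the number of Eichler integrations we obtain an upper bound, which is attained in the examples of Section \ref{sec:depth}. We do not determine this number for every module, and we do not give closed formulas for the walls or the quasi-polynomials.

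By Theorem \ref{thm:main}, the sign functions can be removed exactly when $\ee$ is distinguished. Distinguished orbits also appear in the criterion of Shan, Yan, and Zhao \cite{SYZ}, stated there as a conjecture, for a simple affine vertex algebra to be quasi-lisse. It would be interesting to read off the iterated integrals from the associated variety.

Parafermion characters at arbitrary level are, up to elementary factors, Fourier coefficients of $N_\Lambda/D$. Theorem \ref{thm:modular} describes the numerator, and the methods of \cite{BKMN1} apply to the Fourier coefficients of $1/D$. Combining the two should give the modular properties of these characters, and exact formulas of Rademacher type for weight multiplicities.

\end{document}
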